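# Volume doubling under non-negative Ollivier curvature: false in general, true at most points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ollivier asked for a Bishop–Gromov theorem for non-negatively curved Markov chains. For chains of bounded geometry, we settle the question in its volume doubling form. Doubling is false: there is a non-negatively curved subgraph of $\mathbb Z^2$, with conductances bounded above and below, whose doubling ratios grow like a power of the radius along a sequence of scales. Its random walk has displacement $\sqrt{n\log n}$ along a sequence of times, which is the largest order possible. On the other hand, two independent walks from any vertex stay within $O(\sqrt n)$ of each other. It follows that, at each scale, doubling and diffusivity hold at most vertices of a finite graph. This proves the averaged form of the Hutchcroft–Münch diffusivity conjecture, with optimal dependence on time and degree.

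## 1. Introduction

Let $G=(V,E)$ be a connected, locally finite graph with graph distance $d$ and balls $B(x,r)$. Give its edges symmetric conductances $c(x,y)>0$, and put

$$m(x)=\sum_y c(x,y),\qquad P(x,y)=\tfrac12\mathbf 1_{x=y}+\frac{c(x,y)}{2m(x)}.$$

Let $(X_n)$ be the chain with kernel $P$. Let $Z_t=X_{N_t}$, where $N$ is an independent rate-one Poisson process. The generator of $Z$ is $L=P-I$, and its kernel is $P_t=e^{tL}$.

The graph is **non-negatively curved** in the sense of Ollivier [O1] if, for all $x,y$,

$$W_1(P(x,\cdot),P(y,\cdot))\le d(x,y).$$

Here $W_1$ is the Wasserstein distance for $d$. It suffices to check the inequality on edges.

Call $G$ **$p$-elliptic** if $P(x,y)\ge p$ for all neighbours $x,y$, where $0<p\le\frac12$. Call it **$p$-bounded** if also $m(x)\ge p\,m(y)$ for all $x,y\in V$. These conditions exclude the trivial counterexamples to doubling, such as large hypercubes and the biased walk on $\mathbb Z$. An unweighted graph of maximum degree $\Delta$ is $p$-bounded with $p=1/(2\Delta)$.

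### Previous results

Problem L of [O2] asks for a discrete Bishop–Gromov theorem. The Riemannian theorem gives polynomial volume growth. It also gives the stronger, scale-invariant doubling inequality $|B(x,2r)|\le C|B(x,r)|$.

For unweighted non-negatively curved graphs of bounded degree, the following is known.

* Salez [S] proved that they are not expanders. Münch and Salez [MS] gave quantitative bounds and ruled out cutoff for sparse transitive chains.
* Hutchcroft and Münch conjectured polynomial growth and the diffusive bound $\mathbb E_x d(x,X_n)^2\le C_\Delta n$; see [BHM]. Zhou [Z] proved the bound $n^{1+o(1)}$.
* For transitive graphs, Brena, Hutchcroft and Münch [BHM] proved growth $r^{O(\Delta^3)}$, and diffusivity with a non-explicit constant. For finite graphs they proved $\mathbb E\,d(X_0,X_n)^2\le C_\Delta n(\log n)^{3/2}$ from a uniformly random start.
* Polynomial growth without transitivity is proved in the recent preprints [A, B]. By the Carne–Varopoulos inequality, it implies $\mathbb E_xd(x,X_n)^2\le C_\Delta n\log n$.

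For Bakry–Émery curvature, a different notion, Guo, Huang and Huang [GHH] proved doubling on unweighted graphs of bounded degree.

### Results

**Theorem 1 (doubling fails).** There are $p_0,c_0>0$, an infinite non-negatively curved $p_0$-bounded weighted subgraph of $\mathbb Z^2$, and a vertex $o$, such that:

1. $|B(o,2r)|\ge c_0r^{1/40}|B(o,r)|$ for infinitely many $r$;
2. $\mathbb E_o d(o,X_n)\ge c_0\sqrt{n\log n}$ for infinitely many $n$;
3. the scale-invariant elliptic Harnack inequality fails.

There is also a sequence of finite non-negatively curved $p_0$-bounded weighted subgraphs of $\mathbb Z^2$ on which $Z$ has total variation cutoff.

The next theorem shows that such superdiffusion can only come from drift, since the law of the walk always spreads at most diffusively.

**Theorem 2 (diffusive spread).** Let $G$ be non-negatively curved and $p$-elliptic. Let $X,X'$ be independent walks from the same vertex. Then for $n\ge1$ and $s\ge0$,

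$$\mathbb E\,d(X_n,X_n')^2\le \frac{65n}{p},\qquad \mathbb P\Big(d(X_n,X'_n)\ge 8\sqrt{n/p}+s\Big)\le e^{-s^2/(4n)}.$$

**Theorem 3 (most points).** Let $G$ be finite, non-negatively curved and $p$-elliptic, and let $\pi=m/m(V)$.

1. For every $n$, $\ \mathbb E_\pi d(X_0,X_n)^2\le 65n/p$.
2. For every integer $r\ge1$ and every $u\ge1024/p$,
$$\pi\big\{x:\ m(B(x,2r))>e^{33u/p}\,m(B(x,r))\big\}\le4e^{-u/8}.$$

Moreover, every non-negatively curved unweighted transitive graph of degree $\Delta$, finite or infinite, satisfies

$$\mathbb E_xd(x,X_n)^2\le130\,\Delta n,\qquad |B(x,2r)|\le e^{C\Delta^2}|B(x,r)|,$$

where $C$ is an absolute constant.

For unweighted graphs, part 1 removes the logarithm from the averaged bounds above. The order $\Delta n$ is attained on large tori of dimension $\Delta/2$.

Parts 1 and 2 of Theorem 1 are optimal, apart from the values of the constants and of the exponent $1/40$:

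**Theorem 4.** If $G$ is non-negatively curved and $p$-bounded, then for all $x$ and all $r,n\ge2$,

$$|B(x,r)|\le r^{C/p^2},\qquad \mathbb E_xd(x,X_n)^2\le Cp^{-2}\,n\log n,$$

where $C$ is an absolute constant.

**Scope.** I do not settle pointwise doubling or pointwise diffusivity when all conductances equal one. Theorem 1 shows that any proof in that case must use more than upper and lower bounds on the conductances. Theorem 4 is included to show sharpness, and I claim no priority for polynomial growth. I have not had access to the full texts of [A, B] or the related preprint [H], so their methods may overlap with Sections 3–5.

**Method.** Durmus, Fort and Moulines [DFM] use a coupling under which the distance is a supermartingale, and obtain a subgeometric rate from a drift inequality on the product space. Non-negative curvature is exactly their weak contraction hypothesis, for the graph metric. Similar couplings appear here in two places. In Section 2 we verify the curvature of our graph with such a coupling. In Section 3 we apply the contraction to one argument of $d(\cdot,\cdot)$ and the subgeometric coupling rate to the other.

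## 2. The counterexample

We show that every slowly varying log-concave sequence occurs, up to constants, as a sequence of sphere sizes. Write $|x|=d(o,x)$ and call this the level of $x$.

**Proposition 5.** There is $\eta>0$ with the following property. Let $I=\{0,1,2,\dots\}$, or $I=\{0,\dots,N\}$ with $N\ge2$ even. Let $(A_n)_{n\in I}$ be log-concave, with $A_n\ge\frac12$ and equality at the endpoints of $I$. Suppose that

$$|A_{n+1}-A_n|\le\eta A_n^{-4}.$$

Then there is a non-negatively curved rooted subgraph of $\mathbb Z^2$, with conductances in $[\eta,2]$ and set of levels $I$, such that:

* (i) level $n$ has $\asymp A_n$ vertices;
* (ii) from any vertex at level $n$, the walk moves to level $n+1$ with probability $a_n/2$ and to level $n-1$ with probability $(1-a_n)/2$, where
$$a_n=\frac{A_n}{A_{n-1}+A_n}$$
at interior levels, $a_0=1$, and $a_N=0$ if $I$ is finite;
* (iii) $d(x,y)\le\big||x|-|y|\big|+O(A_{|x|}+A_{|y|})$.

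**Proof.** Implied constants are absolute and do not depend on $\varepsilon$ or $\eta$. We first fix a small $\varepsilon>0$, and then take $\eta$ much smaller than $\varepsilon^2$.

**Step 1: a profile.** Let $\Phi(s)=s^2/(1+s)$ for $s\ge0$, and $\Phi(s)=0$ for $s\le0$. This function is convex, non-decreasing and 1-Lipschitz. Put

$$J(s)=\Phi(s)-\Phi(s-1),\qquad \omega(s)=\frac{J(s)}{J(s)+J(s+1)}\qquad(s\ge0).$$

Then $J$ is non-decreasing, $0\le J\le1$, and $J(s)=1-\frac1{s(s+1)}\ge\frac12$ for $s\ge1$. So $\omega$ is Lipschitz and $\omega\le\frac12$. We claim that

$$\omega(s+1)-\omega(s)\ge\tfrac12(s+3)^{-4}\qquad(s\ge0).\tag{1}$$

The left side equals $J(s+1)^2-J(s)J(s+2)$ divided by a positive number at most $4$.

For $0\le s\le1$, concavity of $J$ on $[1,2]$ gives $J(s+1)\ge\frac12+\frac s3$. Also $J(s)\le\frac s2$. So the numerator is at least $(\frac12+\frac s3)^2-\frac s2\ge\frac3{16}$.

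For $s\ge1$, we compute

$$J(s+1)-\frac{J(s)+J(s+2)}2=\frac3{s(s+1)(s+2)(s+3)}.$$

By the arithmetic–geometric mean inequality and $J(s+1)\ge\frac56$, the numerator is at least $2(s+3)^{-4}$. This proves (1).

**Step 2: the graph.** Define $w_n\ge1$ by $\Phi(w_n)=A_n$, and put $\rho_n=\eta w_n^{-4}$. We have $w_n/2\le A_n\le w_n$, and $\Phi'\ge\frac34$ on $[1,\infty)$. Hence

$$|A_{n\pm1}-A_n|+|w_{n\pm1}-w_n|=O(\rho_n),\qquad\rho_{n\pm1}\asymp\rho_n.\tag{2}$$

Let

$$V=\{(n,z)\in I\times\mathbb Z:\ n+z\text{ even},\ 0\le z\le w_n+1-\varepsilon\},\qquad o=(0,0).$$

Join two points of $V$ whenever they differ by $(\pm1,\pm1)$. This is an induced subgraph of a rotated copy of $\mathbb Z^2$.

Each endpoint of $I$ carries a single vertex, which is a leaf. A vertex $(n,z)$ with $z\ge1$ is adjacent to $(n-1,z-1)\in V$. The vertices with $z\in\{0,1\}$ form a path. It follows that $|(n,z)|=n$, and that (i) and (iii) hold.

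**Step 3: the conductances.** We define them through a stream function. Let $\Phi_\varepsilon=\Phi\cdot\mathbf 1_{[\varepsilon,\infty)}$, and set

$$U(n,j)=\frac{\Phi_\varepsilon(w_n-j)}{A_n}\quad(j\ge0),\qquad U(n,-1)=1.$$

Note that $U(n,0)=1$ and $0\le U\le1$.

Each edge has an *inner* end $(k,z)$ and an *outer* end $(l,z+1)$, with $|k-l|=1$. Give it the conductance

$$A_{\min(k,l)}\,\big[U(l,z)-U(k,z+1)\big].\tag{3}$$

By (2), this equals $\Phi_\varepsilon(w_l-z)-\Phi_\varepsilon(w_k-z-1)+O(\eta)$. The outer end lies in $V$, so $w_l-z\ge\varepsilon$. The conductance therefore lies between $J(\varepsilon)-O(\eta)$ and $1+\varepsilon^2+O(\eta)$, and hence in $[\varepsilon^2/3,2]$.

Formula (3) also gives the value zero to absent edges. Indeed, if $z=-1$ then both values of $U$ are $1$, and if $w_l-z<\varepsilon$ then both are $0$.

Let $x=(n,z)$ be at an interior level, and let $k=n\pm1$. By (3), the conductances from $x$ to $(k,z+1)$ and to $(k,z-1)$ are respectively

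$$A_{\min(n,k)}[U(k,z)-U(n,z+1)],\qquad A_{\min(n,k)}[U(n,z-1)-U(k,z)].$$

Their sum is $A_{\min(n,k)}$ times a quantity that does not depend on $k$. This proves (ii).

Given that the walk moves from $x$ to level $n\pm1$, it increases $z$ with probability

$$\omega^\pm(x)=\frac{U(n\pm1,z)-U(n,z+1)}{U(n,z-1)-U(n,z+1)}.$$

Write $s(x)=w_n-z$. If $z=0$, then $\omega^\pm(x)=1$. If $s(x)\le0$, then $\omega^\pm(x)=0$. In all other cases,

$$\omega^\pm(x)=\omega(s(x))+O\big(\rho_n+\varepsilon^2\mathbf 1_{s(x)<2}\big).\tag{4}$$

To see this, multiply the numerator and denominator by $A_n$ and use (2). The difference $\Phi-\Phi_\varepsilon$ is at most $\varepsilon^2$ and vanishes on $[\varepsilon,\infty)$. The main term of the denominator, $J(s(x))+J(s(x)+1)$, is at least $\frac12$.

**Step 4: two inequalities.** Let $x,y$ be adjacent, at interior levels $n$ and $n+1$. Write $y-x=e=(1,\pm1)$, and put $e'=(1,\mp1)$. We claim that

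$$P(x,x+e')\le P(y,y+e'),\qquad P(y,y-e')\le P(x,x-e').\tag{5}$$

If $y$ is the outer end, these inequalities read

$$a_n(1-\omega^+(x))\le a_{n+1}(1-\omega^+(y)),\qquad(1-a_{n+1})\,\omega^-(y)\le(1-a_n)\,\omega^-(x).\tag{6}$$

If $x$ is the outer end, they read

$$a_n\,\omega^+(x)\le a_{n+1}\,\omega^+(y),\qquad(1-a_{n+1})(1-\omega^-(y))\le(1-a_n)(1-\omega^-(x)).\tag{7}$$

By (2), both $a_n$ and $a_{n+1}$ equal $\frac12+O(\rho_n)$. Call the inner end $x_{\rm in}$ and the outer end $x_{\rm out}$, and put $s=s(x_{\rm out})$.

*Case $s>0$.* We have

$$\omega^\pm(x_{\rm in})-\omega^\pm(x_{\rm out})\ge\tfrac14(s+3)^{-4}.$$

If $x_{\rm in}$ has second coordinate $0$, this follows from (4) and $\omega\le\frac12$. Otherwise $s(x_{\rm in})=s+1+O(\rho_n)$, and it follows from (1) and (4). Here the error $O(\varepsilon^2)$ occurs only when $s<2$, and the error $O(\rho_n)$ is negligible because $s+3=O(w_n)$.

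For small $\eta$, this gap also dominates the $O(\rho_n)$ errors in $a_n$ and $a_{n+1}$. So (6) or (7) holds, as appropriate.

*Case $s\le0$.* Now $\omega^\pm(x_{\rm out})=0$. In (6), the second inequality is trivial. The first holds because $\omega^+(x)\ge c(x,y)/4\ge\varepsilon^2/12$, which dominates $O(\eta)$. In (7), the first inequality is trivial, and the second holds because $\omega^-(y)\ge\varepsilon^2/12$.

This proves (5).

**Step 5: the coupling.** For the same edge, couple one step from $x$ and one step from $y$ as follows.

* With probability $P(x,x+e')$, both walkers move by $e'$.
* With probability $P(y,y-e')$, both walkers move by $-e'$.
* Every remaining move is made by one walker, with its remaining probability, while the other stays.
* Otherwise both stay.

All these probabilities are non-negative, by (5) and because each walker moves with probability $\frac12$.

After a joint move the walkers are adjacent, since the subgraph is induced. The possible solo moves are $\pm e$ and $-e'$ from $x$, and $\pm e$ and $+e'$ from $y$. So in every case the new distance equals the new level of the second walker minus that of the first. By (ii), its expectation is

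$$1+(a_{n+1}-\tfrac12)-(a_n-\tfrac12).$$

This is at most $1$, since log-concavity gives $a_{n+1}\le a_n$.

Each remaining edge joins a leaf $x$ to its neighbour $y$. For such an edge, let the first walker move to $y$ exactly when the second leaves $y$. The distance then stays equal to $1$. ∎

### Proof of Theorem 1, parts 1–3

Let $r_0=0$, let $r_1$ be a large power of $2$, and let $r_{k+1}=r_k^2$ for $k\ge1$. Define

$$\lambda_k=\frac{\log r_k}{20\,r_k},\qquad A_0=\tfrac12,\qquad A_{n+1}=e^{\lambda_k}A_n\quad(r_{k-1}\le n<r_k).$$

The $\lambda_k$ decrease, so $A$ is log-concave. Also $A_{r_k}\le(r_1\cdots r_k)^{1/20}\le r_k^{1/10}$. Thus, for $r_{k-1}\le n<r_k$,

$$(A_{n+1}-A_n)A_n^4\le2\lambda_k\sqrt{r_k}\le\eta$$

once $r_1$ is large. Proposition 5 gives a non-negatively curved graph, which is $p_0$-bounded with $p_0=\eta/16$.

Fix $k$ and write $r=r_k$, $\lambda=\lambda_k$. Then

$$A_{n+j}\ge e^{\lambda j}A_n\qquad(n,j\ge0,\ n+j\le r).\tag{8}$$

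*Part 1.* By (i) and (8), $|B(o,r)|/|B(o,r/2)|\gtrsim e^{\lambda r/2}=r^{1/40}$.

*Part 2.* The level has drift $a_n-\frac12$. This is non-negative everywhere, and at least $\frac12\tanh(\lambda/2)\ge\lambda/5$ below level $r$.

Let $\tau$ be the hitting time of level $r$, let $t=\lceil r/\lambda\rceil$, and let $q=\mathbb P_o(\tau\le t)$. Optional stopping gives

$$\mathbb E_o|X_t|\ge\mathbb E_o|X_{t\wedge\tau}|\ge\max\{rq,\ \tfrac15\lambda t(1-q)\}\ge r/6.$$

Since $t\asymp r^2/\log r$, we have $r\asymp\sqrt{t\log t}$.

*Part 3.* By (ii), the function $h(x)=\sum_{j=|x|}^{r}A_j^{-1}$ is positive and harmonic on levels $1,\dots,r-1$. If $|x|=r/2$, these levels contain $B(x,r/4)$. The ball $B(x,r/8)$ contains a vertex $y$ at level $3r/8$. By (8), $h(y)/h(x)\ge e^{\lambda r/8}=r^{1/160}$, which is unbounded in $k$. ∎

The cutoff assertion is proved in Section 6.

## 3. Diffusive spread

In Sections 3–5, $G$ is non-negatively curved and $p$-elliptic.

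### A coupling

For $x\ne y$, let $Q$ be an optimal coupling of $P(x,\cdot)$ and $P(y,\cdot)$. Let $x_1$ be a neighbour of $x$ that is closer to $y$. Define jumps from $(x,y)$ as follows.

* For $x'\ne x_1$, jump to $(x',y')$ at rate $Q(x',y')$.
* For each $y'$, make two separate jumps, to $(x_1,y)$ and to $(x,y')$, each at rate $Q(x_1,y')$.

On the diagonal, the two coordinates move together. Call the resulting generator $\mathcal L$. Each coordinate evolves with generator $L$.

Splitting a jump in this way does not increase the drift of the distance, because $d(x,y')-1\le d(x_1,y')$. A joint jump changes the distance by at most $2$, and a split jump by at most $1$. Hence

$$\mathcal Ld\le0,\qquad\mathcal L(d^2)\le4.\tag{9}$$

Off the diagonal, the distance drops by one at rate at least $p$.

The next estimates are known [M, S]. We include a proof by a drift inequality, a tool also used in [DFM].

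**Lemma 6.** For all $x,y$ and $t>0$,

$$W_1(P_t(x,\cdot),P_t(y,\cdot))\le d(x,y),\qquad\|P_t(x,\cdot)-P_t(y,\cdot)\|_{\ell^1}\le\frac{6\,d(x,y)}{\sqrt{pt}}.$$

**Proof.** By (9), the coupled distance $D_t$ is a supermartingale. This gives the first bound.

For $R>0$, let $\psi(u)=R^2-(R-u)_+^2$. This function is concave and non-decreasing. For $1\le u\le R$ it satisfies $\psi(u-1)-\psi(u)+\psi'(u)=-1$. Therefore

$$\mathcal L(\psi\circ d)\le-p\,\mathbf 1_{0<d\le R}.$$

By Dynkin's formula, $p\int_0^t\mathbb P(0<D_s\le R)\,ds\le\psi(D_0)\le2RD_0$. Also $\mathbb P(D_s>R)\le D_0/R$, and $\mathbb P(D_s>0)$ is non-increasing in $s$. So

$$\mathbb P(D_t>0)\le\frac{2RD_0}{pt}+\frac{D_0}R.$$

Take $R=\sqrt{pt}$. The $\ell^1$ distance is at most $2\,\mathbb P(D_t>0)$. ∎

### Proof of Theorem 2

The statement is an analogue of Bamler's concentration bound for heat kernels on Ricci flows [Ba]. Define

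$$h_t(x,y)=\sum_{z,z'}P_t(x,z)P_t(y,z')\,d(z,z'),\qquad\sigma_t(x)=h_t(x,x).$$

The generator of two independent walks is a bounded operator on $\ell^\infty(V^2)$, and it maps $d$ to a bounded function. So $t\mapsto h_t-d$ is continuously differentiable in $\ell^\infty(V^2)$. Since $h_t$ is symmetric,

$$(\partial_t-L)\sigma_t(x)=\sum_{y\ne x}P(x,y)\big[2h_t(x,y)-h_t(x,x)-h_t(y,y)\big].$$

Fix a neighbour $y$ of $x$ and put $\nu=P_t(x,\cdot)-P_t(y,\cdot)$. The bracket equals

$$-\sum_z\nu(z)\Big(\sum_{z'}d(z,z')\,\nu(z')\Big).$$

Since $d(z,\cdot)$ is 1-Lipschitz, the first bound in Lemma 6 shows that the inner sum has absolute value at most $1$ for every $z$. By the second bound, the bracket is then at most $6/\sqrt{pt}$.

As $\sum_{y\ne x}P(x,y)\le\frac12$, we get $(\partial_t-L)\sigma_t\le3/\sqrt{pt}$. Since $\sigma_0=0$, Duhamel's formula yields

$$\mathbb E\,d(Z_t,Z_t')=\sigma_t(x)\le6\sqrt{t/p}.$$

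We have $\mathbb E\,d(X_n,Z_n)\le\mathbb E|N_n-n|\le\sqrt n$. Therefore

$$\mathbb E\,d(X_n,X'_n)\le8\sqrt{n/p}.$$

Now reveal the $2n$ steps of $X$ and $X'$ one at a time. The kernel $P$ preserves 1-Lipschitz functions. So the conditional expectation of $d(X_n,X'_n)$ is a 1-Lipschitz function of the newly revealed position, which ranges over a set of diameter at most $2$. Each martingale increment thus lies, conditionally, in an interval of length $2$.

The Azuma–Hoeffding inequality gives the tail bound. The variance is at most $2n$, so the second moment is at most $64n/p+2n\le65n/p$. ∎

## 4. From spread to volume

We need a log-Harnack inequality of the type introduced by Wang [W]. See [LH] for such inequalities for Markov chains. We prove the version we need by a two-point maximum principle.

**Lemma 7.** Let $\Psi_t(D)=\frac2p\big(\frac{D^2}t+\frac{2D}{\sqrt t}\big)$. For every finitely supported $\varphi\ge0$,

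$$P_t\varphi(x)\le\log P_te^\varphi(y)+\Psi_t(d(x,y)).\tag{10}$$

Consequently, the relative entropy satisfies

$$\mathrm{KL}\big(P_t(x,\cdot)\,\|\,P_t(y,\cdot)\big)\le\Psi_t(d(x,y))\le\frac2p\Big(\frac{2d(x,y)^2}t+1\Big).\tag{11}$$

**Proof.** Put $g_\tau=\log P_\tau e^\varphi\ge0$ and

$$F(\tau,x,y)=P_\tau\varphi(x)-g_\tau(y)-\Psi_\tau(d(x,y)).$$

By Jensen's inequality, $F\le0$ when $x=y$. Suppose that $F$ has a positive supremum on $(0,t]\times V^2$.

Consider a set $\{F\ge a\}$ with $a>0$. On it, $x\ne y$ and $\Psi_\tau(d(x,y))\le\|\varphi\|_\infty$. So $\tau$ is bounded away from $0$ and $d(x,y)$ is bounded. Also $P_\tau\varphi(x)\ge a$, which confines $x$ to a finite set. The supremum is therefore attained, at some $(\tau,x,y)$ with $D=d(x,y)\ge1$. At that point $(\partial_\tau-\mathcal L)F\ge0$.

Write $\delta(y')=g_\tau(y')-g_\tau(y)$. Then

$$(\partial_\tau-L)g_\tau(y)=\sum_{y'}P(y,y')\big(e^{\delta(y')}-1-\delta(y')\big),$$

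and every term is non-negative. Let $y_1$ be a neighbour of $y$ that is closer to $x$. From $F(\tau,x,y_1)\le F(\tau,x,y)$ we get

$$\delta(y_1)\ge\Psi_\tau(D)-\Psi_\tau(D-1)\ge\frac{2b}p,\qquad\text{where } b=\frac D\tau+\frac2{\sqrt\tau}.$$

Hence $(\partial_\tau-L)g_\tau(y)\ge p\,\delta(y_1)^2/2\ge2b^2/p$. Using (9),

$$(\partial_\tau-\mathcal L)F\le\frac2p\Big(-b^2+\frac{D^2}{\tau^2}+\frac D{\tau^{3/2}}+\frac4\tau\Big)<0.$$

This contradiction proves (10).

By truncation and adding constants, (10) extends to all bounded $\varphi$. The variational formula for relative entropy then gives (11). ∎

**Lemma 8.** If $S$ is finite and $P_t(x,S)\ge\frac12$, then for every $R$,

$$m(B(x,R))\le4\exp\Big(\frac4p\Big(\frac{2R^2}t+1\Big)\Big)\,m(S).$$

**Proof.** Let $y\in B(x,R)$ and $a=-\log P_t(y,S)$. Applying (10) to $\varphi=a\mathbf 1_S$ gives $a/2\le\log2+\Psi_t(R)$. So $P_t(y,S)\ge\frac14e^{-2\Psi_t(R)}$. Now use $m(S)=\sum_ym(y)P_t(y,S)$. ∎

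## 5. Proofs of Theorems 4 and 3

### Proof of Theorem 4

Let $H_t(x)$ be the Shannon entropy of $P_t(x,\cdot)$. Each step of $X$ has at most $1/p$ outcomes, and $N_1$ has entropy less than $2$. So $H_1(x)\le2+\log(1/p)$.

For integers $t\ge1$, Theorem 2 gives

$$\|d(Z_t,Z'_t)\|_{L^2}\le\sqrt{65t/p}+2\sqrt t\le10\sqrt{t/p}.$$

By the chain rule, convexity of relative entropy, and (11),

$$\begin{aligned}H_{2t}(x)-\mathbb E_xH_t(Z_t)&=\mathbb E_x\,\mathrm{KL}\big(P_t(Z_t,\cdot)\,\|\,P_{2t}(x,\cdot)\big)\\&\le\mathbb E\,\mathrm{KL}\big(P_t(Z_t,\cdot)\,\|\,P_t(Z'_t,\cdot)\big)\le401/p^2.\end{aligned}$$

By induction, $\sup_xH_{2^k}(x)\le401(k+1)/p^2$.

Choose $t=2^k\in[r^2,2r^2)$, and let $S=\{z:P_t(x,z)\ge e^{-2H_t(x)}\}$. Then $|S|\le e^{2H_t(x)}$, and $P_t(x,S)\ge\frac12$ by Markov's inequality. Lemma 8 and $p$-boundedness give

$$|B(x,r)|\le4p^{-1}e^{12/p}e^{2H_t(x)}\le r^{C/p^2}.$$

The Carne–Varopoulos inequality [C] states that

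$$P^n(x,y)\le2\sqrt{m(y)/m(x)}\;e^{-d(x,y)^2/(2n)}.$$

Hence $\mathbb P_x(d(x,X_n)>s)\le2p^{-1/2}|B(x,n)|\,e^{-s^2/(2n)}$. Integrating the minimum of this bound and $1$ gives

$$\mathbb E_xd(x,X_n)^2\le2n\big(1+\log(2p^{-1/2}|B(x,n)|)\big).$$

The volume bound completes the proof. ∎

### Proof of Theorem 3

Let $S\subset V$ be finite, let $S^{(n)}$ be its $n$-neighbourhood, and let $f\ge0$. Condition on the position at time $n$ and use reversibility:

$$\begin{aligned}\sum_{x\in S}m(x)\,\mathbb E_xf(d(x,X_{2n}))&=\sum_ym(y)\,\mathbb E_y\big[\mathbf 1_{X_n\in S}\,f(d(X_n,X'_n))\big]\\&\le m(S^{(n)})\sup_y\mathbb E_yf(d(X_n,X'_n)).\end{aligned}\tag{12}$$

Taking $S=V$ shows that, under $\mathbb P_\pi$, the variable $d(X_0,X_{2n})$ satisfies both bounds of Theorem 2.

*Part 1.* Even times are covered by this observation. For odd times,

$$\mathbb E_\pi d(X_0,X_{2n+1})^2\le130n/p+2\le65(2n+1)/p.$$

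*Part 2.* Every $y\in B(x,k+1)$ has $P(y,B(x,k))\ge p$, so $m(B(x,k+1))\le m(B(x,k))/p$. The doubling ratio is thus at most $p^{-r}\le e^{r/p}$. This settles the case $u>r$.

Suppose $u\le r$, and put $t=r^2/u\ge u$. The Chernoff bound gives $\mathbb P(N_t>2t)\le e^{-t/3}\le e^{-u/8}$.

Condition on a value $N_t\le2t$, and put $n=\lfloor N_t/2\rfloor\le t$. If $d(Z_0,Z_t)>r$, then $d(X_0,X_{2n})\ge r$. Since $8\sqrt{n/p}\le r/4$, this has probability at most $e^{-9r^2/(64t)}\le e^{-u/8}$. Therefore

$$\mathbb P_\pi(d(Z_0,Z_t)>r)\le2e^{-u/8}.\tag{13}$$

By Markov's inequality, $P_t(x,B(x,r))\ge\frac12$ outside a set of $\pi$-measure at most $4e^{-u/8}$. For such $x$, Lemma 8 with $R=2r$ bounds the doubling ratio by $4e^{4(8u+1)/p}\le e^{33u/p}$.

*Transitive graphs.* Take $p=1/(2\Delta)$. By Theorem 4, $\inf_Rm(B(x,R+n))/m(B(x,R))=1$ for each $n$. Apply (12) to these balls. By transitivity, $d(x,X_{2n})$ satisfies both bounds of Theorem 2 under every $\mathbb P_x$.

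So part 1 and (13) hold with $\mathbb P_x$ in place of $\mathbb P_\pi$. For $u=1024/p$, the right side of (13) is less than $\frac12$. The argument of part 2 then bounds every doubling ratio by $e^{33u/p}=e^{C\Delta^2}$. ∎

## 6. Cutoff

It remains to prove the last assertion of Theorem 1. For large $r$, apply Proposition 5 with

$$N=2r,\qquad\lambda=\frac{\log r}{20r},\qquad A_n=\tfrac12e^{\lambda\min(n,\,2r-n)}.$$

Its hypotheses hold because $\lambda\max_nA_n^5\to0$.

Put $v=\frac12\tanh(\lambda/2)$ and $T=r/v$, so that $vr\asymp\log r$. The drift $b_n=a_n-\frac12$ equals $v$ for $0<n\le r$ and $-v$ for $r<n<2r$. At the ends, $b_0=\frac12$ and $b_{2r}=-\frac12$.

Fix $\delta\in(0,1)$ and put $\theta=\delta v$. For the function of the level $g(n)=\cosh(\theta(n-n_0))$, property (ii) gives

$$Lg(n)=\tfrac12(\cosh\theta-1)\,g(n)+b_n\sinh\theta\,\sinh(\theta(n-n_0)).$$

*Lower bound.* Take $n_0=0$. For large $r$, we have $Lg\le(1+\delta/2)v\theta g$. At time $t=(1-\delta)T$ this gives $\mathbb E_og(|Z_t|)\le e^{(1-\delta/2)\theta r}$. Hence

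$$\mathbb P_o\big(|Z_t|\ge(1-\delta/4)r\big)\le2e^{-\delta\theta r/4}\to0.$$

By (i), the levels below $(1-\delta/4)r$ have stationary mass $O(e^{-\delta\lambda r/4})$, which tends to $0$. So the total variation distance from equilibrium at time $(1-\delta)T$ tends to $1$.

*Upper bound.* Take $n_0=r+\frac12$. The drift points towards $n_0$ at every level, and $|\sinh|\ge\cosh-1$. So

$$Lg\le-(1-\delta/3)v\theta g+v\theta.$$

At time $t=(1+\delta)T$, for large $r$ and every starting vertex,

$$\mathbb Eg(|Z_t|)\le e^{\theta(r+1)-(1-\delta/3)(1+\delta)\theta r}+\tfrac32\le3.$$

Thus $\mathbb E\big||Z_t|-r\big|=O(1/\theta)$. By (iii), and since $\max_nA_n\le r^{1/20}$, two walks from arbitrary vertices are then at expected distance $O(1/\theta)$.

Run them for a further time $\delta T$. By Lemma 6, the total variation distance between their laws is

$$O\Big(\frac1{\theta\sqrt{p_0\delta T}}\Big)=O_\delta\big((vr)^{-1/2}\big)\to0.$$

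So the worst-case distance from equilibrium at time $(1+2\delta)T$ tends to $0$. As $\delta$ is arbitrary, there is cutoff at time $T$. ∎
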